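\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\Oh}{\widehat O}
\newcommand{\hX}{\widehat X}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Cover}{\textsc{Cover}}

\title{Fully Dynamic 3-Spanners against an Adaptive Adversary\\ in Subpolynomial Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $3$-spanner of a graph $G$ is a subgraph in which the endpoints of every edge of $G$ are at distance at most $3$. Every $n$-vertex graph has one with $O(n^{3/2})$ edges, and this bound is tight. Under edge insertions and deletions, a $3$-spanner of nearly this size can be maintained in polylogarithmic time per update if the updates are fixed in advance. Against an \emph{adaptive} adversary, which sees the spanner before choosing the next update, the best published update time is $\tilde O(\sqrt n)$.

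We close this gap up to subpolynomial factors. We give a randomized algorithm that maintains a $3$-spanner with $n^{3/2+o(1)}$ edges against an adaptive adversary, in expected amortized update time $n^{o(1)}$. The algorithm has two main components. The first repairs a random sample of the edges, so that few pairs of vertices with many common neighbors lose all their paths of length two. The second finds the edges that such losses endanger, using randomness on which the output does not depend.
\end{abstract}

\section{Introduction}

A subgraph $H$ of an undirected graph $G$ is a \emph{$k$-spanner} if the endpoints of every edge of $G$ are at distance at most $k$ in $H$. The parameter $k$ is called the \emph{stretch}. Every $n$-vertex graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges~\cite{ADD}. The smallest stretch that allows a subquadratic size in all graphs is $3$, and the incidence graphs of projective planes show that the size bound $O(n^{3/2})$ is then optimal.

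In the \emph{fully dynamic spanner} problem, edges are inserted into and deleted from $G$, and after each update the algorithm reports the changes to $H$. An \emph{oblivious} adversary fixes all updates in advance. An \emph{adaptive} adversary chooses each update after seeing all previous outputs. The second model is the relevant one whenever the spanner is used by another algorithm whose decisions generate the updates.

Ausiello, Franciosa and Italiano~\cite{AFI} gave deterministic algorithms for stretch $3$ and $5$, with amortized update time proportional to the maximum degree. Against an oblivious adversary the problem is now well understood. Baswana, Khurana and Sarkar~\cite{BKS} maintain $(2k-1)$-spanners with $\tilde O(n^{1+1/k})$ edges in polylogarithmic amortized time; see also~\cite{Elkin,FG,BFH}. These algorithms group the vertices around random centers. Changing the cluster of a vertex is expensive, and the analysis uses the fact that a deletion rarely hits an edge that holds a cluster together. An adversary that sees the spanner can aim at exactly these edges.

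Against an adaptive adversary, the known fast algorithms have a much larger stretch. Bernstein et al.~\cite{BBG} obtain polylogarithmic update time with polylogarithmic stretch. Chuzhoy and Parter~\cite{CP} give a deterministic algorithm with size $n^{1+O(1/k)}$, update time $n^{O(\delta)}$ and stretch $\poly(k)\cdot 2^{O(1/\delta^6)}$. Bhattacharya, Saranurak and Sukprasert~\cite{BSS} singled out spanners as a prominent example of a gap between the two adversaries. They closed the gap for \emph{recourse}, the number of changes to $H$ per update. As a step towards closing it for running time, they maintained a $3$-spanner with $\tilde O(n^{3/2})$ edges in $\tilde O(\sqrt n)$ worst-case update time. This left open whether a constant stretch can be combined with near-optimal size and subpolynomial update time. We show that it can, for stretch $3$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that maintains a subgraph $H$ of an initially empty simple $n$-vertex graph $G$, under $T\le\poly(n)$ edge insertions and deletions chosen by an adaptive adversary. With high probability, $H$ is at all times a $3$-spanner of $G$ with at most $n^{3/2}\cdot2^{O(\log^{2/3}n)}$ edges. The expected total running time is $T\cdot 2^{O(\log^{5/6}n)}$.
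\end{theorem}

The adversary is computationally unbounded and sees $H$, but it does not see the memory or the running time of the algorithm. Unlike the bound of~\cite{BSS}, our time bound is amortized, and our size bound has an overhead of $n^{o(1)}$ rather than a polylogarithmic one. We do not resolve the analogous question for stretch $2k-1$ and size $n^{1+1/k+o(1)}$ when $k\ge3$.

If the edges have lengths in $[1,W]$, we can apply Theorem~\ref{thm:main} separately to each class of edges whose lengths agree up to a factor $1+\epsilon/3$. This gives stretch $3+\epsilon$ with the same update time, and multiplies the size by $O(1+\epsilon^{-1}\log W)$.

\paragraph{Other related work.}
Adaptivity is known to make some dynamic problems much harder, under cryptographic~\cite{BKM} or fine-grained~\cite{BBF} assumptions. Several general ideas in our proof come from earlier work. Resampling in order to defeat an adaptive adversary is central to~\cite{BBG,BSS}. Protecting randomness by making the output independent of it is used, for example, in decremental strong connectivity~\cite{BPW}. Processing updates in nested batches goes back to~\cite{BS}, and was combined with pruning in~\cite{NSW}. Our covering procedure uses the doubling probabilities familiar from parallel and local set cover~\cite{BRS,GMRV}. The analysis uses union bounds over short descriptions, as in sample compression~\cite{LW}, together with a tail bound in the spirit of read-$k$ families~\cite{Finner,GLSS}. Apart from the probabilistic inequalities stated in Section~\ref{sec:prelim}, the proof is self-contained.

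\paragraph{Organization.}
Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:spanner} proves Theorem~\ref{thm:main}, assuming a data structure for paths of length two. That data structure is built in Section~\ref{sec:wedges}, and its main counting lemma is proved in Section~\ref{sec:count}.

\section{Overview of the Proof of Theorem~\ref{thm:main}}\label{sec:overview}

This section is informal and ignores $n^{o(1)}$ factors. Think of a graph with degrees about $\Delta=D\sqrt n$, in which a typical pair of vertices has about $D^2$ common neighbors. A random sample of the edges at rate $1/D$ has $n^{3/2}$ edges, and contains a path of length two, or \emph{wedge}, for each such pair. It is enough to handle deletions. We may also give up on, or \emph{prune}, a few edges per deletion, since these can be passed to a smaller copy of the data structure.

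\paragraph{From wedges to a spanner.}
Suppose that, for an edge $uv$, the sample contains wedges from $u$ to a noticeable fraction of the neighbors of $v$, and vice versa. Every vertex keeps edges to a few random neighbors, its \emph{probes}. It redraws them whenever an edge disappears at the vertex itself or at one of its probes. If $v$ redrew more recently than $u$, then at that moment some probe $c$ of $v$ had a wedge to $u$. Each edge of this wedge is incident to $u$ or to $c$, so the wedge is still there, and $uv$ is spanned.

An edge therefore has to be pruned only after about $\Delta$ of the pairs that it depends on have lost their wedges. A pair matters to $D^2$ edges, so we can afford to lose $\Delta/D^2$ pairs per deletion. Without repairs, the sample may lose $\Delta/D$ pairs per deletion.

\paragraph{Repairing the sample.}
We select pairs $(x,y)$ at random, so that each edge $xw$ lies on wedges of about $D$ selected pairs. For each of them we store a $1/D$ sample of its common neighborhood. This takes linear space. When a batch of deletions removes many edges from $x$ into such a neighborhood, we \emph{fire} the pair and add its stored sample to the spanner. Only $t/D$ firings are needed for $t$ deletions. The adversary controls where we fire, but the whole sequence of firings can be described by about $t/D$ bits. We show that so few bits can harm only $t\Delta/D^2$ pairs. These pairs are called \emph{flagged}.

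\paragraph{Finding the edges to prune.}
There are too many flagged pairs to list. However, we can list the flagged pairs inside a random $1/\Delta$ fraction of all pairs, called a \emph{shift}, in time proportional to the size of the batch. A few fresh shifts thus tell us whether a \emph{given} edge should be pruned. To find the edges that should be tested, we need the full common neighborhoods of all pairs in a shift. This is so expensive that we can afford it only for a few shifts over the whole execution, and the adversary must not learn these. We use them only to nominate candidates, and let fresh shifts make the decisions. With high probability every edge that the fresh test would prune is nominated, so the output does not depend on the hidden shifts.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $n$ is sufficiently large. The notation $\Oh(\cdot)$ hides factors $2^{O(\log^{2/3}n)}$. In particular it hides the cost of dictionary operations, and of drawing a random subset in time proportional to its size.

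\paragraph{Parameters.}
For a large constant $c_0$, we set
\begin{gather*}
\kappa=\lceil c_0\log n\rceil,\qquad h=\lceil\log^{1/3}n\rceil,\qquad b=4^{h^2+1},\\
\theta_j=(10^5h^3)^{h+1-j}\kappa\quad(1\le j\le h+1),\qquad Z=4\theta_1,\qquad
\varphi_i=\tfrac1{200}\,16^{-(h+2)i}\quad(0\le i\le h).
\end{gather*}
Then $b^h>n^2$, and $b$, $Z$ and $1/\varphi_h$ are all $\Oh(1)$. \emph{With high probability} (w.h.p.) means with probability at least $1-n^{-c}$, where $c$ can be made as large as we like by increasing $c_0$. We take union bounds over polynomially many events without comment. Every step of our algorithms takes polynomial time in the worst case, so such unlikely events do not affect expected running times.

\paragraph{Probabilistic inequalities.}
Let $S$ be a sum of independent $[0,1]$-valued random variables, with mean $\mu$. We use the following forms of the Chernoff and Bernstein bounds:
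\begin{align*}
&\Pr[S\le\mu/2]\le e^{-\mu/8}, &&\Pr[S\ge2a]\le e^{-a/3}\ \text{ for }a\ge\mu,\\
&\Pr[S\ge a]\le2^{-a}\ \text{ for }a\ge6\mu, &&\Pr[|S-\mu|>\mu/2+a]\le2e^{-a/5}\ \text{ for }a\ge0.
\end{align*}

\begin{theorem}[Finner~\cite{Finner}]\label{thm:finner}
Let $g_1,\dots,g_s$ be nonnegative functions of a finite family of independent random variables, such that at most $k$ of the functions depend on any one variable. Then $\mathbb E\prod_ig_i\le\prod_i(\mathbb E\,g_i^k)^{1/k}$.
\end{theorem}

\paragraph{Nested intervals.}
In a sequence of at most $n^2$ deletions, \emph{time $\tau$} is the step at which the $\tau$th deletion is processed. Write $\tau\ge1$ in base $b$, and let $\tau'$ be obtained by setting its least significant nonzero digit to zero. Define $I_\tau=\{\tau'+1,\dots,\tau\}$. Iterating $\tau\mapsto\tau'$ gives the \emph{chain} $0=\tau_0<\tau_1<\dots<\tau_j=\tau$ of $\tau$. We call $j\le h$ the \emph{depth} of $\tau$. Thus $\tau_k$ has depth $k$, and $I_{\tau_1},\dots,I_{\tau_j}$ partition $\{1,\dots,\tau\}$.

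\begin{observation}\label{obs:intervals}
If $\tau_k\le\sigma\le\tau$, then $\tau_k$ is in the chain of $\sigma$. If $\sigma\in I_\tau$, then $I_\sigma\subseteq I_\tau$. Every time lies in at most $bh$ intervals, so $\sum_{\tau\le t}|I_\tau|\le bht$ and $\sum_{\sigma\in I_\tau}|I_\sigma|\le bh|I_\tau|$.
\end{observation}
\begin{proof}
All numbers between $\tau_k$ and $\tau$ agree with $\tau_k$ in its least significant nonzero digit and in all higher digits. This gives the first two assertions. If $\sigma\in I_\tau$, then $\tau$ is determined by $\sigma$ together with the position and the value of the least significant nonzero digit of $\tau$.
\end{proof}

\section{Maintaining the Spanner}\label{sec:spanner}

We derive Theorem~\ref{thm:main} from an algorithm that handles only deletions, and may prune edges.

\begin{theorem}\label{thm:dec}
There are a number $\Lambda=\Oh(1)$ and a randomized algorithm that, given a simple graph $G$ with at most $n$ vertices and with $m$ edges, undergoing edge deletions, maintains a subgraph $H$ of the current graph and a growing set $\Pi$ of pruned edges. W.h.p., for every $t\ge0$, after $t$ deletions:
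\begin{enumerate}
\item $|\Pi|\le\Lambda t$;
\item the endpoints of every current edge outside $\Pi$ are at distance at most $3$ in $H$; and
\item $H$ has $\Oh(n^{3/2})$ edges.
\end{enumerate}
The expected total time is $\Oh(m+1)$. The adversary may see both $H$ and $\Pi$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that the first guarantee always holds, by ignoring excess pruned edges in the unlikely event that it fails. Let $\beta=2^{\lceil\log^{5/6}n\rceil}$. We define an algorithm $\mathcal A(M)$ for initially empty graphs that never have more than $M$ edges, and run $\mathcal A(n^2)$.

If $M\le n$, then $\mathcal A(M)$ keeps all edges. Otherwise it works in phases. At the start of a phase, it initializes the algorithm of Theorem~\ref{thm:dec} on the current graph, and a new empty copy of $\mathcal A(M/\beta)$. Inserted edges, and current edges that become pruned, are inserted into the copy. A deletion is passed to each of the two structures that contains the edge. If an update would cause the copy to receive more than $M/\beta$ updates in total, we start a new phase instead. The output is the union of the two outputs.

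The recursion has depth $O(\log^{1/6}n)$, so Theorem~\ref{thm:dec} gives the stretch and the size. During $t$ updates of a phase, the copy receives at most $(\Lambda+1)t$ updates. A completed phase therefore has at least $M/(\beta(\Lambda+1))$ updates, and these pay the expected cost $\Oh(M)$ of the next decremental structure. The first phase starts from an empty graph. The amortized cost $a(M)$ thus satisfies
\[
a(M)\le\Oh(\beta)+(\Lambda+1)\,a(M/\beta),
\]
and $a(n^2)\le\beta\cdot 2^{O(\log^{2/3}n\,\cdot\,\log^{1/6}n)}=2^{O(\log^{5/6}n)}$.
\end{proof}

The rest of this section proves Theorem~\ref{thm:dec}.

\subsection{Wedges, Shifts and Types}

Let $\Delta=\lceil2m/n\rceil\le n$, and let $D_0$ be the largest integer with $ZD_0^2\le\Delta^2/(8000n)$. If $D_0<\kappa$, then $m=\Oh(n^{3/2})$ and we keep all edges. So assume that $D_0\ge\kappa$. Then $\Delta\ge\sqrt n$ and $m/D_0=\Oh(n^{3/2})$. For $0\le i\le h$, put $D_i=b^{i/2}D_0$ and $\ell_i=ZD_i^2=b^i\ell_0$.

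We split every vertex of degree $d$ into $\lceil d/\Delta\rceil$ copies, each receiving at most $\Delta$ of its edges. A path in the split graph maps to a walk of the same length in the original graph, so we may work in the split graph. It has $n'\le2n$ vertices, and $n'\Delta\le4m+2n\le5m$.

From now on, $N(v)$ denotes the neighborhood of $v$ in the split graph \emph{before any deletions}. A \emph{pair} is an ordered pair $(u,c)$ of distinct vertices. We write $L(u,c)=N(u)\cap N(c)$, and call $|L(u,c)|$ the \emph{codegree} of the pair. A \emph{wedge} of the pair is a path $u,w,c$. For a set $F$ of pairs and an oriented edge $e=(u,v)$, let
\[
f_F(e)=\frac1\Delta\,\bigl|\{c\in N(v):(u,c)\in F\}\bigr|.
\]

Choose a uniformly random coloring $\chi$ of the vertices by $\mathbb Z_\Delta$. W.h.p., every neighborhood has at most $\kappa$ vertices of each color. We fix such a coloring, and group the adjacency lists by color. For $r\in\mathbb Z_\Delta$, \emph{shift $r$} is the set of pairs $(u,c)$ with $\chi(u)+\chi(c)=r$. We can compute all nonempty sets $L(u,c)$ of a shift in time $\Oh(m)$: for each oriented edge $(u,w)$, scan the neighbors of $w$ of color $r-\chi(u)$.

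A \emph{test} consists of $\rho=\lceil\kappa^2/\varphi_h\rceil$ independent uniformly random shifts. Its estimate $\tilde f_F(e)$ is the average, over these shifts, of the number of vertices $c\in N(v)$ such that $(u,c)$ lies both in $F$ and in the shift.

\begin{lemma}\label{lem:test}
Let $\eta\ge\varphi_h$, and let the test be independent of $F$. W.h.p., for every oriented edge $e$: if $f_F(e)\ge2\eta$ then $\tilde f_F(e)\ge\eta$, and if $f_F(e)<\eta/2$ then $\tilde f_F(e)<\eta$.
\end{lemma}
\begin{proof}
The quantity $\rho\tilde f_F(e)/\kappa$ is a sum of $\rho$ independent $[0,1]$-valued variables, with mean $\rho f_F(e)/\kappa$. Since $\rho\eta/\kappa\ge\kappa$, the Chernoff bounds apply.
\end{proof}

Let $Q_i$ be the set of pairs of codegree at least $\ell_i$. Note that $Q_h=\emptyset$. We draw one test and compute the codegrees in its shifts. The \emph{type} of an oriented edge $e$ is the largest $i$ with $\tilde f_{Q_i}(e)\ge\varphi_i$, if there is such an index. If $e$ has type $i$, then $i<h$ and $\ell_i\le\Delta$, and w.h.p.
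\begin{equation}\label{eq:type}
f_{Q_i}(e)\ge\varphi_i/2\qquad\text{and}\qquad f_{Q_{i+1}}(e)<2\varphi_{i+1}.
\end{equation}
An edge is \emph{typed} if both its orientations have a type.

\begin{lemma}\label{lem:typed}
W.h.p., at most $m/4$ edges are not typed.
\end{lemma}
\begin{proof}
At most $n'\Delta/40\le m/8$ oriented edges $(u,v)$ have $|N(v)|\le\Delta/40$. Consider any other oriented edge $e=(u,v)$ with no type. By Lemma~\ref{lem:test}, $f_{Q_0}(e)<1/100$. So at least $\Delta/40-1-\Delta/100\ge\Delta/100$ wedges $u,v,c$ belong to pairs of codegree less than $\ell_0$. The total number of such wedges is at most $(n')^2\ell_0\le n'\Delta^2/4000$. Hence there are at most $n'\Delta/40\le m/8$ such oriented edges.
\end{proof}

The graph formed by the edges that are not typed is handled recursively, with $O(\log n)$ levels of recursion. It is thus enough to span or prune the typed edges. All current edges, including those that are pruned or not typed, remain available for use in $H$.

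Our main tool is the next theorem, which is proved in Section~\ref{sec:wedges}.

\begin{theorem}\label{thm:wedge}
Let $D\ge\kappa$ be an integer with $\ell:=ZD^2\le\Delta$. There is a randomized algorithm that maintains a subgraph $H_D$ of the current graph under edge deletions, and implicitly defines, at each time $\tau\ge1$, a set $F_\tau$ of \emph{flagged} pairs. W.h.p., the following hold at every time $t\ge0$.
\begin{description}
\item[(W1)] Every pair of codegree at least $\ell$ that is not in $F_1\cup\dots\cup F_t$ has a wedge in $H_D$.
\item[(W2)] The set $F_1\cup\dots\cup F_t$ contains $\Oh(t\Delta/\ell)$ pairs of codegree less than $b\ell$.
\item[(W3)] The graph $H_D$ has $\Oh(m/D)$ edges, and has undergone $\Oh(m)$ changes.
\item[(W4)] Given $\tau\le t$ and a shift, a query lists the pairs of $F_\tau$ in that shift. Its expected time, averaged over all $\Delta$ shifts, is $\Oh(|I_\tau|)$.
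\end{description}
Queries do not change the data structure. The expected total time, excluding queries, is $\Oh(m)$. The adversary may see $H_D$ and the sets $F_\tau$.
\end{theorem}

We run an independent copy of this algorithm with $D=D_i$ for each $i$ with $\ell_i\le\Delta$. Let $H_0$ be the union of the graphs $H_{D_i}$; it has $\Oh(n^{3/2})$ edges. For a set $I$ of times, let $F^i(I)$ be the set of pairs that the $i$th copy flags at some time in $I$.

\subsection{Pruning}

For type $i$, we use the thresholds $\eta_{i,j}=2\cdot16^j\varphi_{i+1}$, for $0\le j\le h$. We first specify which typed edges are pruned at a time $\tau$ of depth $j$, without regard to efficiency. The rules are applied after the structures of Theorem~\ref{thm:wedge} have been updated.
\begin{description}
\item[(P1)] If a vertex has lost more than $\varphi_h\Delta/8$ edges, prune its edges.
\item[(P2)] For each $i$, draw a fresh test. Prune every unpruned edge that has an orientation $e$ of type $i$ with $\tilde f_{F^i(I_\tau)}(e)\ge\eta_{i,j}$.
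\end{description}
Let $J^i_\tau$ be the set of pairs of codegree less than $b\ell_i$ that the $i$th copy flags \emph{for the first time} during $I_\tau$.

\begin{lemma}\label{lem:prune}
W.h.p., the following hold at every time $\tau\ge1$, where $j$ is the depth of $\tau$.
\begin{enumerate}
\item If $e$ has type $i$ and is an orientation of an unpruned typed edge, then $f_{F^i(\{1,\dots,\tau\})}(e)\le\varphi_i/8$.
\item If an orientation $e$ of type $i$ causes a pruning in (P2) at time $\tau$, then $f_{J^i_\tau}(e)\ge\eta_{i,j}/4$.
\item The number of edges pruned so far is $\Oh(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau_0,\dots,\tau_j$ be the chain of $\tau$. By Lemma~\ref{lem:test}, if $e$ survives at time $\tau_k$, then $f_{F^i(I_{\tau_k})}(e)<2\eta_{i,k}$. The first assertion follows, since $\sum_{k=1}^h2\eta_{i,k}\le5\cdot16^h\varphi_{i+1}\le\varphi_i/8$.

If $e$ causes a pruning at time $\tau$, then $f_{F^i(I_\tau)}(e)\ge\eta_{i,j}/2$. It survived at times $\tau_1,\dots,\tau_{j-1}$, so pairs flagged before $I_\tau$ contribute at most $\sum_{k<j}2\eta_{i,k}\le2\eta_{i,j}/15$ to this value. By~\eqref{eq:type}, pairs of codegree at least $b\ell_i=\ell_{i+1}$ contribute at most $\eta_{i,0}\le\eta_{i,j}/16$. This proves the second assertion.

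A pair $(u,c)$ is counted in $f_F(e)$ for exactly $|L(u,c)|$ oriented edges $e$. Let $F$ be the set of pairs counted in (W2) for the $i$th copy at time $\tau$. Then $\sum_ef_F(e)\le|F|\,b\ell_i/\Delta=\Oh(\tau)$. By the second assertion, every orientation of type $i$ that has caused a pruning contributes at least $\eta_{i,1}/4$ to this sum. So (P2) has pruned $\Oh(\tau)$ edges. Rule (P1) has pruned at most $16\tau/\varphi_h$ edges.
\end{proof}

\begin{lemma}\label{lem:hidden}
There is an implementation of (P1) and (P2), with expected total time $\Oh(m)$, that w.h.p.\ prunes exactly the specified edges at all times.
\end{lemma}
\begin{proof}
Rule (P1) needs only counters. For (P2), we draw an additional \emph{hidden} test at initialization, and store all nonempty sets $L(u,c)$ in its shifts. Their total size is $\Oh(m)$. At each time $\tau$ and for each $i$, we use (W4) to list the pairs of the hidden shifts that are flagged at time $\tau$. Those of codegree less than $b\ell_i$ that are flagged for the first time are appended to a log. The pairs of $J^i_\tau$ in the hidden shifts then form a suffix of this log.

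The \emph{candidates} are the oriented edges $(u,v)$ with $v\in L(u,c)$ for a pair $(u,c)$ in this suffix. We apply (P2) to the candidates only. To do so, we list the pairs of $F^i(I_\tau)$ in the fresh shifts, by a query for each $\sigma\in I_\tau$. The estimate for each candidate then takes $\Oh(1)$ time.

For the analysis, consider the \emph{ideal execution}, in which (P2) is applied to all edges, with the same adversary and the same random choices. Its outputs, and hence its deletions and flagged pairs, are independent of the hidden test. Suppose that $e$ causes a pruning in the ideal execution. By Lemma~\ref{lem:prune}, $f_{J^i_\tau}(e)\ge\eta_{i,j}/4\ge2\varphi_h$. By Lemma~\ref{lem:test}, the hidden estimate $\tilde f_{J^i_\tau}(e)$ is positive w.h.p., so $e$ is a candidate. By induction on time, the two executions coincide w.h.p.

It remains to bound the work along the ideal execution. Each log entry is scanned at most $bh$ times, so there are $\Oh(m)$ candidates in total. Each shift in a query, whether fresh or hidden, is uniformly random and independent of the execution up to the time being queried. By (W4) and Observation~\ref{obs:intervals}, the queries at time $\tau$ take expected time $\Oh(|I_\tau|)$. This sums to $\Oh(m)$.
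\end{proof}

\subsection{Completing the Proof of Theorem~\ref{thm:dec}}

Let $p=4\kappa/(\varphi_h\Delta)\le1$. Every vertex $v$ keeps a set $P(v)$ of \emph{probes}, drawn by including each vertex of $N(v)$ independently with probability $p$. The output $H$ consists of $H_0$ and all current edges $vc$ with $c\in P(v)$. W.h.p., every set of probes has size $\Oh(1)$, so $H$ has $\Oh(n^{3/2})$ edges.

A vertex is \emph{touched} in an update if an edge incident to it is deleted from $G$ or leaves $H_0$. At the end of the update, after pruning, we redraw $P(v)$ for every $v$ such that $v$ or a vertex of $P(v)$ was touched.

\begin{lemma}\label{lem:stretch}
W.h.p., at all times, the endpoints of every current unpruned typed edge are at distance at most $3$ in $H$.
\end{lemma}
\begin{proof}
Consider a moment at which $P(v)$ is drawn, and a current unpruned typed edge $uv$, where $(u,v)$ has type $i$. Call $c\in N(v)$ \emph{useful} if the edge $vc$ is present and $(u,c)$ has a wedge in $H_0$. By~\eqref{eq:type}, (W1), Lemma~\ref{lem:prune} and (P1), the number of useful vertices is at least
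\[
\varphi_i\Delta/2-\varphi_i\Delta/8-\varphi_h\Delta/8\ge\varphi_h\Delta/4.
\]
The draw is independent of the past, so it misses all of them with probability at most $e^{-\kappa}$. Assume that this never happens.

Now fix a time and an edge $uv$ as in the statement. By symmetry, assume that the last draw of $v$ took place in the same update as the last draw of $u$, or later. At that moment $P(v)$ contained a useful vertex $c$. None of $u,v,c$ has been touched since, as otherwise $u$ or $v$ would have redrawn. Both edges of the wedge from $u$ to $c$, and the edge $cv$, are therefore still in $H$.
\end{proof}

\begin{lemma}\label{lem:redraw}
W.h.p., for every $s$, a sequence of updates with $s$ touches in total causes $\Oh(s)$ redraws.
\end{lemma}
\begin{proof}
Imagine that the successive sets $P(v)$ of every vertex are sampled in advance. The redraws are then determined by the sequence of touched vertices and its division into updates. There are at most $(4n)^s$ such sequences with $s$ touches. Fix one.

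At most $s$ redraws occur because the vertex itself is touched. To count the others, associate a trial with each touch of a vertex $c$ and each $v\in N(c)$. The trial succeeds if this is the first touch of a member of the current set $P(v)$. We reveal whether $c\in P(v)$ only when a trial needs it. Each trial then succeeds with conditional probability at most $p$, so the number of successes is dominated by a binomial variable with mean $s\Delta p$. It is at least $6s\Delta p=\Oh(s)$ with probability at most $2^{-\kappa s}$. A union bound over all $s\ge1$ and all sequences covers the sequence that actually occurs.
\end{proof}

By (W3), there are $\Oh(m)$ touches in total. We store with each vertex $c$ the vertices $v$ that have $c\in P(v)$. Maintaining the probes then takes time $\Oh(m)$. Together with Lemmas~\ref{lem:typed} and~\ref{lem:prune}--\ref{lem:stretch}, this proves Theorem~\ref{thm:dec}.

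\section{Maintaining Wedges -- Proof of Theorem~\ref{thm:wedge}}\label{sec:wedges}

We give each vertex a left copy and a right copy, and call these copies \emph{ends}. The pair $(u,c)$ is identified with the set $\{x,y\}$, where $x$ is the left copy of $u$ and $y$ is the right copy of $c$. An end inherits the neighborhood and the colors of its vertex. An \emph{arc} is a tuple $(x,w)$, where $x$ is an end and $w\in N(x)$. Every edge gives rise to four arcs, which are deleted with it. For a set $X$ of arcs, we write $X(x)=\{w:(x,w)\in X\}$.

The elements of $L(x,y)$ are the \emph{points} of the pair $\{x,y\}$. A point $w$ is \emph{broken} once $(x,w)$ or $(y,w)$ has been deleted.

\subsection{Stored Lists and the Covering Procedure}

Choose a second uniformly random vertex coloring $\psi$, with $q=\lceil\Delta/D\rceil$ colors. W.h.p., every neighborhood has at most $2D$ vertices of each color. Consider all triples $(x,y,w)$ such that $\{x,y\}$ is a pair, $\psi(x)=\psi(y)$ and $w\in L(x,y)$. There are at most $2D$ triples for each arc $(x,w)$, and we have direct access to them after grouping $N(w)$ by $\psi$. We draw two independent samples of the triples, each at rate $1/D$, in expected time $\Oh(m)$.

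We call $y$ a \emph{list of $x$} if $\{x,y\}$ is a pair, $\psi(x)=\psi(y)$, and the first sample has at most $2b\ell/D$ triples $(x,y,\cdot)$. The list \emph{contains} the points of $L(x,y)$. It \emph{stores} those points $w$ for which $(x,y,w)$ is in the second sample. By the Chernoff bounds, w.h.p.:
\begin{itemize}
\item if $\{x,y\}$ is a pair with $\psi(x)=\psi(y)$ and codegree less than $b\ell$, then $y$ is a list of $x$;
\item every list contains at most $4b\ell$ points, and stores at most $8b\ell/D=8bZD$ points; and
\item every vertex is contained in at most $2D$ lists of any one end.
\end{itemize}

A list can be \emph{fired} at most once during the whole execution. Its stored points have no influence on the algorithm before it is fired. The following procedure chooses lists to fire, and does not look at any stored points. Its input is an end $x$ and a set $B\subseteq N(x)$. A point of $B$ is \emph{uncovered} if no list fired so far in the current call contains it.

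\medskip\noindent\fbox{\begin{minipage}{0.96\linewidth}
\textbf{Procedure $\Cover(x,B)$.} For $s=0,1,\dots,\lceil\log D\rceil$, perform stage $s$:
\begin{enumerate}
\item Sample the points of $B$ independently at rate $1/D$. For each sampled point, scan the lists of $x$ that contain it. If the point is uncovered, it gives a vote to each of them.
\item Let $K_s$ be the set of lists of $x$ that have never been fired, and that received at least $\kappa$ votes in each of the stages $0,\dots,s$.
\item In a fixed order, fire each list of $K_s$ independently with probability $\pi_s=\min\{1,2^s/D\}$.
\end{enumerate}
\end{minipage}}\medskip

\begin{lemma}\label{lem:cover}
The procedure takes expected time $\Oh(|B|)$. W.h.p., it fires $O(|B|\log n/D)$ lists, and afterwards every list of $x$ that has never been fired contains fewer than $2\kappa D$ uncovered points.
\end{lemma}
\begin{proof}
A stage samples $|B|/D$ points in expectation, and scans at most $2D$ lists for each. This gives the time bound.

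W.h.p., in every stage, a list with at least $2\kappa D$ uncovered points receives at least $\kappa$ votes, and a list with fewer than $\kappa D/2$ receives fewer than $\kappa$ votes. An unfired list that ended with at least $2\kappa D$ uncovered points would therefore belong to every set $K_s$. This is impossible, since $\pi_s=1$ in the last stage.

If $|B|<\kappa D/2$, then nothing is fired, so assume otherwise. We claim that, at the start of stage $s$, every uncovered point lies in at most $2\kappa/\pi_s$ lists of $K_s$. For $s=0$ this holds because $2D\le2\kappa/\pi_0$. For $s\ge1$, a point that lies in more than $\kappa/\pi_{s-1}$ lists of $K_{s-1}$ stays uncovered in stage $s-1$ with probability at most $e^{-\kappa}$. The claim follows from $K_s\subseteq K_{s-1}$ and $\pi_s\le2\pi_{s-1}$.

Double counting gives $|K_s|\cdot\kappa D/2\le|B|\cdot2\kappa/\pi_s$. So the expected number of firings in stage $s$ is at most $4|B|/D$. Since $4|B|/D\ge2\kappa$, their number is at most $8|B|/D$ w.h.p.
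\end{proof}

\subsection{Layers and Flagged Pairs}

At each time $\tau\ge0$ we build \emph{layer $\tau$}. It has an implicit set $C_\tau$ of \emph{covered} arcs, an explicit set of \emph{raw} arcs, and a subset $X_\tau$ of the raw arcs.
\begin{itemize}
\item If $\tau=0$ or $|I_\tau|\ge m/D$, the layer is \emph{full}. All arcs are covered. The raw arcs are a fresh sample of all arcs at rate $1/D$, and they all belong to $X_\tau$.
\item Otherwise, for every end $x$ that lost an arc during $I_\tau$, we call $\Cover(x,B)$, where $B$ is the set of all $w$ such that $(x,w)$ was deleted during $I_\tau$. An arc $(x,w)$, deleted or not, is covered if some list fired in this call contains $w$. It is raw if some such list stores $w$. It belongs to $X_\tau$ if the \emph{first} list fired in this call that contains $w$ also stores $w$.
\end{itemize}
At time $\tau$, the layers in the chain of $\tau$ are \emph{active}. The graph $H_D$ consists of the undeleted edges that underlie raw arcs of active layers. We keep all old layers and all deletion times in memory.

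By Lemma~\ref{lem:cover}, a layer that is not full has $O(|I_\tau|\log n/D)\cdot8bZD=\Oh(|I_\tau|)$ raw arcs. A full layer has $O(m/D)$ raw arcs w.h.p. So every layer $\tau\ge1$ has size $\Oh(\min\{|I_\tau|,m/D\})$, and is built in expected time $\Oh(|I_\tau|)$. Each layer is active during a single interval of time. Observation~\ref{obs:intervals} now gives (W3) and the total time bound.

For the analysis, extend $X_\tau$ to a set $\hX_\tau$ by adding each arc outside $C_\tau$ independently with probability $1/D$. Thus $X_\tau=\hX_\tau\cap C_\tau$.

\begin{observation}\label{obs:fresh}
Condition on the execution up to the choice of the lists fired at time $\tau$, and on $\hX_0,\dots,\hX_{\tau-1}$. Then $\hX_\tau$ contains each arc independently with probability $1/D$. In particular, $\hX_0,\hX_1,\dots,\hX_m$ are independent samples of the arcs at rate $1/D$.
\end{observation}
\begin{proof}
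The membership of distinct arcs in $\hX_\tau$ is decided by distinct coins. None of these coins has influenced the execution, because a list is fired only once. If the adversary stops early, we complete the sequence with independent samples.
\end{proof}

There are at most $2\Delta$ arcs $(\cdot,w)$, and $\Delta/D\ge\kappa$. So w.h.p., for every $\tau$ and $w$,
\begin{equation}\label{eq:indeg}
\text{at most $4\Delta/D$ arcs of the form $(\cdot,w)$ belong to $\hX_\tau$.}
\end{equation}

\begin{definition}
Let $\tau\ge1$ have chain $\tau_0,\dots,\tau_j$. An arc is \emph{old} if it lies in $X_{\tau_0}\cup\dots\cup X_{\tau_{j-1}}$, and \emph{new} if it lies in $X_\tau$. It may be both. For a pair $\{x,y\}$ at time $\tau$:
\begin{itemize}
\item its \emph{damage} is the number of points $w$ such that $(x,w)$ and $(y,w)$ are both old, and at least one of them was deleted during $I_\tau$;
\item its \emph{gain} is the number of unbroken points $w$ such that each of $(x,w)$ and $(y,w)$ is old or new, and at least one of them is new.
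\end{itemize}
The set $F_\tau$ consists of the pairs with damage at least $\theta_j$ and gain less than $2\theta_{j+1}$.
\end{definition}

\begin{proof}[Proof of (W1)]
W.h.p., every pair $\{x,y\}$ of codegree at least $ZD^2$ has at least $Z/2=2\theta_1$ points in $X_0(x)\cap X_0(y)$. Consider such a pair that has not been flagged by time $t$, and let $\tau_0,\dots,\tau_j$ be the chain of $t$. Let $k\ge1$ be the last index such that the damage at time $\tau_k$ is at least $\theta_k$, and let $k=0$ if there is none.

In both cases, at time $\tau_k$ the pair has at least $2\theta_{k+1}$ unbroken points with both arcs in $X_{\tau_0}\cup\dots\cup X_{\tau_k}$. If such a point is broken by time $t$, it is counted in the damage at some time $\tau_{k'}$ with $k'>k$. These damages sum to at most $\sum_{k'>k}\theta_{k'}<2\theta_{k+1}$. So one of the points is still unbroken, and its wedge lies in $H_D$.
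\end{proof}

Property (W2) is the content of the next lemma, since $\ell=\Oh(D^2)$. We prove it in Section~\ref{sec:count}.

\begin{lemma}\label{lem:count}
W.h.p., for every $t$, the set $F_1\cup\dots\cup F_t$ contains $\Oh(t\Delta/D^2)$ pairs of codegree less than $b\ell$.
\end{lemma}

\subsection{Responding to Queries}

We now prove (W4). The sets $X_\sigma$ are not stored explicitly, so we first explain how to test whether an arc $(x,w)$ belongs to $X_\sigma$. If the layer is full or the arc is not raw, a lookup suffices. Otherwise, let $z$ be the first list of $x$ fired at time $\sigma$ that stores $w$; we record it with the raw arc. We scan the lists of $x$ that contain $w$ in random order, and stop when we find one that was fired at time $\sigma$ before $z$. The arc belongs to $X_\sigma$ if and only if there is none.

If $z$ is the $k$th list fired in that call that contains $w$, the scan takes at most $(2D+1)/k\le3D/k$ steps in expectation. Define the \emph{price} of the arc to be $3D/k$ in this case, and $0$ when a lookup suffices. Condition on the fired lists. The prices of distinct arcs are then independent and at most $3D\le3\Delta$. Each value of $k$ has probability at most $1/D$, so each price has mean $O(\log n)$. Hence, w.h.p., in every layer and for every vertex $w$, the arcs $(\cdot,w)$ have total price $O(\Delta\kappa)$.

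To answer a query for time $\tau$ and a shift, we go over all arcs $(x,w)$ that were deleted during $I_\tau$ or are raw in layer $\tau$. There are $\Oh(|I_\tau|)$ of them. For each one, there are at most $\kappa$ ends $y$ such that $w\in N(y)$ and $\{x,y\}$ is a pair in the shift. For each such $y$, we do the following.
\begin{enumerate}
\item Test whether $(y,w)\in X_\sigma$, for every $\sigma$ in the chain of $\tau$.
\item If at least one answer is positive, perform the same tests for $(x,w)$.
\end{enumerate}
This finds every point that contributes to the damage or the gain of a pair in the shift. After removing duplicates, we tally the points and output the flagged pairs.

Fix $(x,w)$. For a uniformly random shift, a given end $y$ is examined with probability at most $1/\Delta$. The scans in the first step therefore take $O(h\kappa)$ steps in expectation. By~\eqref{eq:indeg}, the second step is performed $O(h/D)$ times in expectation, and each time takes $O(hD)$ steps. The expected time per arc is $\Oh(1)$, which proves (W4).

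\section{Proof of Lemma~\ref{lem:count}}\label{sec:count}

We define five kinds of exceptional pairs. We show that every flagged pair is exceptional, and that there are few exceptional pairs.

Consider a time $\tau\ge1$ with chain $\tau_0,\dots,\tau_j$, and a pair $\{x,y\}$ with a distinguished end $x$. We use the following sets:
\begin{align*}
U_\tau(x)&=\{w:(x,w)\text{ was deleted during }I_\tau\text{ and is not in }C_\tau\},\\
Y_\tau(x)&=\{w:(x,w)\text{ was deleted during }I_\tau\text{ and is old at time }\tau\},\\
R&=L(x,y)\cap C_\tau(x),\\
R_k&=\{w\in R:k\text{ is the largest index in }\{0,\dots,j\}\text{ with }w\in C_{\tau_k}(y)\}.
\end{align*}
Since layer $0$ is full, the sets $R_0,\dots,R_j$ partition $R$.

\begin{definition}
A pair $\{x,y\}$ is \emph{exceptional by time $t$} if it is of one of the following kinds. In the last three, the condition has to hold for some $\tau\le t$ and some choice of the distinguished end $x$.
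\begin{description}
\item[Depleted.] At least $\kappa D^2$ of its points are broken by time $t$.
\item[Undercut.] At least $\kappa D$ of its points $w$ have the following property: one of the arcs $(x,w),(y,w)$ was deleted by time $t$, and the other lies in $\hX_\sigma$ for a layer $\sigma$ that was active just before this deletion.
\item[Unlucky.] We have $|Y_\tau(x)\cap N(y)|\le\theta_jD/(12h)$, and yet at least $\theta_j/2$ elements of $Y_\tau(x)$ lie in $\bigcup_{k<j}\hX_{\tau_k}(y)$.
\item[Heavy.] We have $|U_\tau(x)\cap N(y)|\ge8\kappa D$.
\item[Deviant.] For some $0\le k\le j$,
\[
|\hX_{\tau_k}(x)\cap R|>\frac{2|R|}{D}+\kappa D\qquad\text{or}\qquad|\hX_{\tau_k}(y)\cap R_k|<\frac{|R_k|}{2D}-\kappa D.
\]
\end{description}
\end{definition}

\subsection{Flagged Pairs are Exceptional}

\begin{claim}\label{claim:flag}
W.h.p., for every $\tau$, every pair in $F_\tau$ is exceptional by time $\tau$.
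\end{claim}
\begin{proof}
In the notation above, let $S=\bigcup_{k=0}^j(\hX_{\tau_k}(y)\cap R_k)$, and let $S'$ be the set of points of $S$ that are unbroken at time $\tau$. By Observation~\ref{obs:fresh}, the following hold w.h.p.\ for all times, pairs and choices of the distinguished end.
\begin{itemize}
\item[(a)] If fewer than $\kappa D^2$ points are broken at time $\sigma$, then at most $2\kappa D$ of these points lie in $\hX_\sigma(y)$. Indeed, the $\sigma$th deletion is chosen before layer $\sigma$ is built.
\item[(b)] If $|S'|\ge\kappa D$, then $|S'\cap\hX_\tau(x)|\ge|S'|/(2D)$. Indeed, $S'$ is determined by the past, by $C_\tau$ and by $\hX_\tau(y)$, and $\hX_\tau(x)$ is independent of these.
\end{itemize}

Consider a pair that is not exceptional by time $\tau$, and whose damage at time $\tau$ is at least $\theta:=\theta_j$. We show that its gain is at least $2\theta_{j+1}$. Throughout we use $\theta\ge10^5h^3\kappa$.

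\emph{The set $R$ is large.} Name the ends so that, for at least $\theta/2$ of the points $w$ counted in the damage, $(x,w)$ was deleted during $I_\tau$. These points lie both in $Y_\tau(x)$ and in $\bigcup_{k<j}\hX_{\tau_k}(y)$. As the pair is not unlucky, $|Y_\tau(x)\cap N(y)|>\theta D/(12h)$. As it is not heavy, fewer than $8\kappa D$ elements of this set lie outside $C_\tau(x)$. Hence $|Y_\tau(x)\cap R|\ge\theta D/(24h)$. The arcs that define $Y_\tau(x)$ are old, so $|\hX_{\tau_k}(x)\cap R|\ge\theta D/(24h^2)$ for some $k<j$. As the pair is not deviant,
\[
\frac{|R|}{D}\ge\frac{\theta D}{96h^2},\qquad\text{and then}\qquad
|S|\ge\frac{|R|}{2D}-(h+1)\kappa D\ge\frac{\theta D}{192h^2}-(h+1)\kappa D.
\]

\emph{Few points of $S$ are broken.} Let $w\in\hX_{\tau_k}(y)\cap R_k$ be broken at time $\tau$. There are three cases.
\begin{itemize}
\item The point was already broken at time $\tau_k$. The pair is not depleted, so by (a) there are at most $2\kappa D$ such points for each $k$.
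\item The arc $(y,w)$ was deleted during $I_{\tau_{k'}}$ for some $k'>k$. By the definition of $R_k$, we have $w\in U_{\tau_{k'}}(y)$. The pair is not heavy, so there are fewer than $8\kappa D$ such points for each $k'$.
\item The arc $(x,w)$ was deleted after time $\tau_k$. By Observation~\ref{obs:intervals}, layer $\tau_k$ was active just before this deletion. The pair is not undercut, so there are fewer than $\kappa D$ such points in total.
\end{itemize}
Therefore
\[
|S'|\ge\frac{\theta D}{192h^2}-12(h+1)\kappa D\ge\frac{\theta D}{400h^2}.
\]

\emph{The gain is large.} For $w\in S'$, the arc $(y,w)$ is old or new, because $R_k\subseteq C_{\tau_k}(y)$. If moreover $w\in\hX_\tau(x)$, then $(x,w)$ is new, because $R\subseteq C_\tau(x)$. By (b), the gain is at least $\theta/(800h^2)\ge2\theta_{j+1}$.
\end{proof}

\subsection{Counting Exceptional Pairs}

\begin{claim}\label{claim:easy}
W.h.p., for every $t$, the number of pairs that are depleted, undercut or unlucky by time $t$ is $\Oh(t\Delta/D^2)$.
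\end{claim}
\begin{proof}
A deletion removes four arcs, and each of them breaks one point in each of at most $\Delta$ pairs. So at most $4t\Delta/(\kappa D^2)$ pairs are depleted. By~\eqref{eq:indeg}, a deleted arc accounts for at most $4(h+1)\Delta/D$ points, over all pairs, in the definition of undercut pairs. So at most $16(h+1)t\Delta/(\kappa D^2)$ pairs are undercut.

For unlucky pairs, fix $\tau$, an end $x$, and an arbitrary vertex set $Y$ of size $s\ge1$ in the role of $Y_\tau(x)$. If $|Y\cap N(y)|\le\theta_jD/(12h)$, then the number of elements of $Y$ in $\bigcup_{k<j}\hX_{\tau_k}(y)$ has mean at most $\theta_j/12$. It reaches $\theta_j/2$ with probability at most $2^{-\theta_j/2}\le2^{-\kappa}$. By Observation~\ref{obs:fresh}, these events are independent for different ends $y$. The probability that $s$ of them occur is thus at most $(2n)^s2^{-\kappa s}$.

Take a union bound over $\tau$, $x$, $s$, and the at most $(2n)^s$ sets $Y$. W.h.p., each choice of $\tau$ and $x$ yields at most $|Y_\tau(x)|$ unlucky pairs. In total there are at most $4\sum_{\tau\le t}|I_\tau|\le4bht$ of them. This suffices, as $\Delta\ge D^2$.
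\end{proof}

By Lemma~\ref{lem:cover} and Observation~\ref{obs:intervals}, w.h.p.\ the number of lists fired by time $t$ is $\Oh(t/D)$, for every $t$. The two remaining claims both rely on this bound.

\begin{claim}\label{claim:heavy}
W.h.p., for every $t$, the number of pairs of codegree less than $b\ell$ that are heavy by time $t$ is $\Oh(t\Delta/D^2)$.
\end{claim}
\begin{proof}
For an end $x$ and a family $\mathcal B$ of nonempty vertex sets, let $\mathcal Y(x,\mathcal B)$ be the set of ends $y$ such that $\{x,y\}$ is a pair of codegree less than $b\ell$, and $y$ has at least $4\kappa$ neighbors in some set of $\mathcal B$. We first show that $\psi$ has the following property w.h.p.
\begin{quote}
$(*)$ For every $x$, every integer $a\ge1$, and every family $\mathcal B$ whose sets have total size at most $a$: if $|\mathcal Y(x,\mathcal B)|\ge\kappa aq$, then more than $a$ ends $y\in\mathcal Y(x,\mathcal B)$ have $\psi(y)=\psi(x)$.
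\end{quote}
For fixed $x$, $a$ and $\mathcal B$, the events $\psi(y)=\psi(x)$ are independent and have probability $1/q$. So $(*)$ fails with probability at most $e^{-\kappa a/8}$. A family can be written as a string of $2a$ symbols, each a vertex or a separator, so there are at most $(2n+1)^{2a}$ families. A union bound proves $(*)$.

Now fix $t$ and $x$. For every $\tau\le t$ with $|U_\tau(x)|\ge8\kappa D$, there is a nonempty set $B_\tau\subseteq U_\tau(x)$ of size at most $2|U_\tau(x)|/D$ such that, for every end $y$,
\begin{align*}
|N(y)\cap U_\tau(x)|\ge8\kappa D\ &\Longrightarrow\ |N(y)\cap B_\tau|\ge4\kappa,\\
|N(y)\cap U_\tau(x)|<2\kappa D\ &\Longrightarrow\ |N(y)\cap B_\tau|<4\kappa.
\end{align*}
Indeed, a random subset at rate $1/D$ has these properties with positive probability. Let $\mathcal B$ be the family of these sets. Let $a_x$ be their total size, plus the number of lists of $x$ fired by time $t$. Then $\sum_xa_x=\Oh(t/D)$.

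If a pair $\{x,y\}$ of codegree less than $b\ell$ is heavy with distinguished end $x$, then $y\in\mathcal Y(x,\mathcal B)$. On the other hand, every $y\in\mathcal Y(x,\mathcal B)$ with $\psi(y)=\psi(x)$ is a list of $x$ that contains at least $2\kappa D$ points of some set $U_\tau(x)$. That layer is not full, so by Lemma~\ref{lem:cover} the list has been fired by time $\tau$. There are at most $a_x$ such lists. By $(*)$, we get $|\mathcal Y(x,\mathcal B)|\le\kappa a_xq$; this is trivial if $a_x=0$. Summing over $x$, and using $q\le2\Delta/D$, proves the claim.
\end{proof}

\begin{claim}\label{claim:deviant}
W.h.p., for every $t$, the number of pairs that are deviant by time $t$ is $\Oh(t\Delta/D^2)$.
\end{claim}
\begin{proof}
A \emph{schedule} is a set of triples $(\sigma,x,y)$, each stating that list $y$ of $x$ is fired at time $\sigma$. There are at most $n^{5s}$ schedules with $s$ triples. Whether a layer is full depends only on its index. So the schedule of the firings up to time $t$ determines all sets $C_\sigma$ with $\sigma\le t$, and hence all the sets $R$ and $R_k$.

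Fix $t$ and an arbitrary schedule with $s$ triples, which need not be the actual one. For each pair $P$, let $d_P\in\{0,1\}$ indicate whether $P$ is deviant by time $t$ when the sets $R$ and $R_k$ are computed from this schedule. These sets are now fixed, so $d_P$ is a function of the samples $\hX_0,\dots,\hX_t$ alone. By Observation~\ref{obs:fresh}, their coins are independent.

The definition of $d_P$ involves at most $n^3$ inequalities, each of which holds with probability at most $2e^{-\kappa D/5}$. If $s=0$, a union bound shows that w.h.p.\ no pair is deviant. In general,
\[
\mathbb E\,e^{Dd_P}\le1+2n^3e^{D-\kappa D/5}\le1+n^{-3}.
\]
The coin that decides whether an arc $(z,w)$ belongs to $\hX_\sigma$ affects $d_P$ only if $z$ is an end of $P$ and $w$ is a point of $P$. There are at most $\Delta$ such pairs. Theorem~\ref{thm:finner}, applied to the at most $4n^2$ functions $e^{Dd_P/\Delta}$, gives
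\[
\mathbb E\exp\Bigl(\frac D\Delta\sum_Pd_P\Bigr)\le(1+n^{-3})^{4n^2/\Delta}\le2.
\]
By Markov's inequality, $\sum_Pd_P\ge\kappa s\Delta/D$ has probability at most $2e^{-\kappa s}$.

Take a union bound over all $t$, all $s\ge1$ and all schedules. W.h.p., the bound $\kappa s\Delta/D$ then holds for the actual schedule as well, however it depends on the samples. For that schedule $s=\Oh(t/D)$.
\end{proof}

Claims~\ref{claim:flag}--\ref{claim:deviant} prove Lemma~\ref{lem:count}. This completes the proof of Theorem~\ref{thm:wedge}, and with it the proof of Theorem~\ref{thm:main}.

\end{document}
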